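\documentclass[12pt]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}

\begin{document}

\title[Square-root cancellation for toric periods]{Square-root cancellation for toric periods of cusp forms over function fields}
\author{Claude}
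\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a vanishing theorem for the cohomology of a cuspidal Hecke eigensheaf on $\Bun_n$, pulled back to the Jacobian of a degree $n$ cover. We apply it to periods of unramified cusp forms on $\GL_n$ over maximal tori, for function fields with a large fixed constant field. For $n=3,4,5$ we obtain square-root cancellation, for all class group twists at once, for every $S_n$-extension outside a power-saving exceptional set. This is an analogue of the Lindel\"of hypothesis for periods with no known expression as $L$-values. We also prove explicit power savings with no exceptional set.
\end{abstract}

\maketitle

\section{Introduction}

Shende and Tsimerman \cite{ST} studied the equidistribution of torus orbits over function fields through the cohomology of subvarieties of Jacobians. Sawin \cite{Sawin} supplied the Betti number bounds that their method needed. Both papers concern tori in a product of two copies of $\PGL_2$. In this paper we treat maximal tori in $\GL_n$, and aim at the true size of the Weyl sums. We begin by defining these sums.

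Fix a smooth projective geometrically connected curve $X$ of genus $\gamma\geq2$ over $\F_q$, of characteristic $p$. Let $\Bun_n$ be the stack of rank $n$ vector bundles on $X$. By a \emph{cusp form} we always mean a cuspidal Hecke eigenfunction $\phi$ on $\Bun_n(\F_q)$ whose Langlands parameter $\sigma$ is geometrically irreducible, with determinant of finite order.

By a \emph{cover} we mean a finite separable map $\pi\colon C\to X$ of degree $n$ from a smooth projective geometrically connected curve. We write $g$ for the genus of $C$, and set
\[ \cA=\pi_*\cO_C,\qquad d=-\deg\cA=g-1-n(\gamma-1),\qquad D=q^{2d}. \]
Thus $D$ is the norm of the relative discriminant.

\begin{definition}
Let $J=\Pic^e(C)$ for some $e$, and let $f\colon J\to\Bun_n$ be the map $L\mapsto\pi_*L$ defined by a Poincar\'e bundle. For a finite order character $\chi$ of $\Pic(C)(\F_q)$, the \emph{toric period} is
\[ \cP(\phi,C,\chi)=\frac1{\#J(\F_q)}\sum_{L\in J(\F_q)}\phi(\pi_*L)\chi(L). \]
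Let $Z\subseteq J$ be the locus where $f$ is not smooth, and let $\delta(C)=\max(\dim Z,0)$.
\end{definition}

All our statements are uniform in $e$, which we omit from the notation. Let $\Aut_\sigma$ be the perverse Hecke eigensheaf attached to $\sigma$. Our geometric result is the following.

\begin{theorem}\label{vanishing}
There is a constant $c$, depending only on $X$ and $\sigma$, such that for every cover $C$ and every lisse sheaf $\cL$ on $J$,
\[ H^i(J_{\overline\F_q},f^*\Aut_\sigma\otimes\cL)=0\qquad\text{unless}\qquad g-c\leq i\leq g+\delta(C)+c. \]
\end{theorem}

Together with a bound for Betti numbers, this gives:

\begin{theorem}\label{period}
There is a constant $A$, depending only on $n$, such that for every cusp form $\phi$, every cover $C$ and every $\chi$,
\[ \cP(\phi,C,\chi)\ll_\phi A^d\,q^{\delta(C)/2}\,D^{-1/4}. \]
\end{theorem}

The factor $A^d$ is at most $D^\varepsilon$ once $q$ is large in terms of $n$ and $\varepsilon$. The problem is then to bound $\delta(C)$, which involves neither $\phi$ nor $\chi$.

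\subsection{Application to square-root cancellation}

Call $C$ an \emph{$S_n$-cover} if the Galois closure of $\F_q(C)/\F_q(X)$ has group $S_n$. For $n=3,4,5$, the number of $S_n$-covers with a given large $D$ is $\asymp D$, by Bhargava, Shankar and Wang \cite{BSW}. Our main result is:

\begin{theorem}\label{main}
For every $\varepsilon>0$ there are $\eta>0$ and $q_0$ with the following property. Let $n\in\{3,4,5\}$, $p>n$ and $q\geq q_0$. Then all but $O(D^{1-\eta})$ of the $S_n$-covers of $X$ of discriminant $D$ satisfy
\[ \cP(\phi,C,\chi)\ll_{\phi,\varepsilon}D^{-1/4+\varepsilon} \]
for every cusp form $\phi$ and every character $\chi$.
\end{theorem}

Since $\#J(\F_q)$ is about $D^{1/2}$, this is square-root cancellation. By Parseval's identity, the mean of $|\cP|^2$ over $\chi$ is the mean of $|\phi\circ f|^2$ divided by $\#J(\F_q)$. So the exponent $1/4$ cannot be improved unless $\phi$ nearly vanishes on the orbit.

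The exceptional set does not depend on $\chi$. Expanding the indicator function of a coset in characters, we therefore get cancellation along sparse suborbits.

\begin{corollary}
Let $C$ be a non-exceptional cover in Theorem \ref{main}, and let $H\subseteq\Pic^0(C)(\F_q)$ be a subgroup of index at most $D^{1/4-2\varepsilon}$. The average of $\phi(\pi_*L)$ over any coset of $H$ is $O_{\phi,\varepsilon}(D^{-\varepsilon})$.
\end{corollary}

With no exceptional set, we prove weaker exponents.

\begin{theorem}\label{every}
Let $\varepsilon>0$, and let $q$ be sufficiently large in terms of $n$ and $\varepsilon$.
\begin{enumerate}
\item If $n=3$ and $p\geq5$, every cover satisfies $\cP(\phi,C,\chi)\ll_\phi D^{-1/6+\varepsilon}$.
\item If $n\geq3$ and $p$ is odd, every cover with geometric monodromy group $S_n$ satisfies $\cP(\phi,C,\chi)\ll_\phi D^{-1/(84n)+\varepsilon}$.
\end{enumerate}
\end{theorem}

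We now compare these results with earlier work. For $n=2$, the decay of toric periods is the cuspidal part of Duke's theorem \cite{Duke}. Waldspurger's formula expresses $|\cP|^2$ through a central $L$-value, and the bound $D^{-1/4+\varepsilon}$ is the Lindel\"of hypothesis for that value. Over function fields it follows from the Riemann hypothesis; see \cite{Saettone}.

For $n\geq3$ a maximal torus is not a spherical subgroup, and no such formula is known. Einsiedler, Lindenstrauss, Michel and Venkatesh \cite{ELMV} proved equidistribution for cubic number fields by measure rigidity, which gives no rate for cusp forms. Lemke Oliver, Thorner and Zaman \cite{LTZ} treated almost all fields of prime degree. Two recent preprints \cite{OA1,OA2} prove equidistribution for totally real fields of prime degree and for primitive totally real quartic fields. We know of no earlier bound of Lindel\"of strength for these periods with $n\geq3$.

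Our results fall short of a full Lindel\"of hypothesis. We do not obtain the exponent $1/4$ for every cover, or for $n\geq6$. We require $q$ to be large, and we do not treat ramified forms or Eisenstein series.

The proof of Theorem \ref{vanishing} uses the idea from \cite{ST} of combining a Lefschetz theorem with duality away from a small set. In our setting the Lefschetz theorem comes from cuspidality: $\Aut_\sigma$ vanishes outside a bounded set of bundles, and $f$ has affine fibers. Eigensheaves were used to bound automorphic forms in \cite{SupNorm}. For Betti numbers, we describe the fibers of $f$ by $O(d)$ equations of degree at most three and apply the method of Katz \cite{Katz}.

For Theorem \ref{main}, the starting point is a theorem of H. Larson \cite{Larson}: the map $f$ is smooth for a general cover of $\PP^1$. Over a fixed finite field, a proper closed subset may contain all the covers, so we need a version in which the bad covers have codimension proportional to $d$. We bound $\delta(C)$ by the dimension of a cone of invariants which still makes sense when $X$ degenerates to a nodal curve. We then attach many rational tails to $X$ and apply Larson's theorem on each tail.

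\section{Terminology}

Let $k=\overline\F_q$. Dimensions and cohomology groups are taken over $k$. Sheaves have coefficients in $\overline{\mathbb Q}_\ell\cong\mathbb C$, and $\mathbb D$ is Verdier duality. We write $\omega$ for the canonical bundle of $X$, and fix $x_0\in X(k)$. A term $O(1)$ may depend on $X$, $n$ and $\sigma$, but never on $C$ or $\chi$. The letter $A$ denotes a constant depending only on $n$, which may change from line to line.

Twisting $L$ by the pullback of a line bundle on $X$ changes neither $|\cP|$ nor $\delta$. We may thus assume $0\leq\deg\pi_*L<n$, and we restrict $\Bun_n$ to these degrees.

We use the following facts from Frenkel, Gaitsgory and Vilonen \cite{FGV}, which rest on the work of L. Lafforgue. The sheaf $\Aut_\sigma$ exists and is mixed, and its trace function is a nonzero multiple of $\phi$. Every Hecke eigensheaf with geometrically irreducible eigenvalue is cuspidal, and so is the extension by zero from an open substack of finite type \cite[\S9]{FGV}. Hecke functors commute with duality, so this applies to $\mathbb D\Aut_\sigma$ as well. Fix a finite type open substack $\cU\subset\Bun_n$ outside which the stalks of both sheaves vanish.

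For a line bundle $L$ on $C$, the algebra $\cA$ is a subbundle of $\End(\pi_*L)$. The quotient $N_L=\End(\pi_*L)/\cA$ has rank $n(n-1)$ and degree $d$.

\begin{definition}
An \emph{orthogonal Higgs field} on $L$ is a section $\theta$ of $\End(\pi_*L)\otimes\omega$ such that $\tr(\theta y)=0$ for all local sections $y$ of $\cA$.
\end{definition}

The differential of $f$ at $L$ is the map $H^1(X,\cA)\to H^1(X,\End(\pi_*L))$, with cokernel $H^1(X,N_L)$. By Serre duality, \emph{$L$ lies in $Z$ if and only if it has a nonzero orthogonal Higgs field.}

Over a Galois closure of $k(C)/k(X)$, the algebra $\cA$ becomes the diagonal matrices. An orthogonal Higgs field then becomes a matrix $(\theta_{ij})$ with zero diagonal.

\section{A vanishing theorem}

Using a Quot scheme, write $\cU=[B/\GL_N]$ with $B$ smooth and quasi-projective. Let $E_b$ be the bundle attached to $b\in B$. Let $Y$ be the scheme of pairs $(b,\iota)$, where $\iota\colon\cA\to\End(E_b)$ is a homomorphism of $\cO_X$-algebras. It is affine over $B$.

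Since $C$ is smooth, $\iota$ makes $E_b$ into a line bundle on $C$. Hence $Y$ is a $\PGL_N$-torsor over $U=f^{-1}(\cU)$. The scheme $Y'=J\times_{\Bun_n}B$ is a $\mathbb G_m$-torsor over $Y$ and a $\GL_N$-torsor over $U$. In particular, $Y'$ is smooth of dimension $g+N^2$, and is covered by $O(1)$ affine open subsets.

\begin{lemma}\label{low}
Let $K$ be $\Aut_\sigma$ or $\mathbb D\Aut_\sigma$, let $\cL$ be lisse on $J$, and put $K_J=f^*K\otimes\cL$. Then the perverse cohomology sheaves of $K_J$ and the groups $H^i(J,K_J)$ vanish in degrees less than $g-O(1)$.
\end{lemma}

\begin{proof}
Let $u\colon Y'\to J$ be the projection. Up to a lisse twist, $u^*K_J$ is the pullback of a fixed complex on $B$. Factor $Y'\to B$ through its graph in $Y'\times B$. Pullback along the projection raises perverse degrees by $\dim Y'$. The graph is locally cut out by $\dim B$ equations, so restriction to it lowers perverse degrees by at most $\dim B$. Thus $u^*K_J$ lies in perverse degrees $\geq g-O(1)$.

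By Artin's theorem, compactly supported pushforward along an affine morphism is left $t$-exact. Applying this to the affine cover of $Y'$, we find that $Ru_!u^*K_J$ and $R\Gamma_c(Y',u^*K_J)$ also lie in degrees $\geq g-O(1)$.

The sheaves $R^iu_!\overline{\mathbb Q}_\ell$ are constant on $U$. They vanish for $i<N^2$, and have rank one for $i=N^2$. As $K_J$ vanishes outside $U$, the projection formula gives a distinguished triangle
\[ K_J[-N^2]\longrightarrow Ru_!u^*K_J\longrightarrow K', \]
where $K'$ is an iterated extension of complexes $K_J[-i]$ with $i>N^2$. So the lowest nonzero perverse cohomology sheaf of the first term injects into that of the second in the same degree. The same holds for hypercohomology. This proves both claims.
\end{proof}

\begin{proof}[Proof of Theorem \ref{vanishing}]
Put $K_1=f^*\Aut_\sigma\otimes\cL$ and $K_2=f^*\mathbb D\Aut_\sigma\otimes\cL^\vee$. Lemma \ref{low} gives the lower bound on $i$.

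Exceptional pullback to $Z$ is left $t$-exact, and perverse sheaves on $Z$ have no cohomology below degree $-\dim Z$. So Lemma \ref{low} implies that $H^j_Z(J,K_2)=0$ for $j<g-\delta(C)-O(1)$. The groups $H^j(J,K_2)$ vanish in this range too, and hence so do the groups $H^j(J-Z,K_2)$.

On $J-Z$, the map $f$ is smooth of relative dimension $g-\dim\Bun_n$. There $\mathbb DK_1$ is isomorphic to $K_2[2g-2\dim\Bun_n]$. By duality,
\[ H^i_c(J-Z,K_1)=0\qquad\text{for } i>g+\delta(C)+O(1). \]
Finally, the stalks of $K_1$ lie in bounded degrees, so $H^i(Z,K_1)=0$ for $i>2\delta(C)+O(1)$. As $\delta(C)\leq g$, the excision sequence finishes the proof.
\end{proof}

\section{A bound for Betti numbers}

Let $\cL_\chi$ be the rank one lisse sheaf on $J$ with trace function $\chi$. Write $b_c(W,K)$ for the sum of the compactly supported Betti numbers of a complex $K$ on $W$. The next lemma is the argument of \cite{Katz}, with coefficients.

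\begin{lemma}\label{katz}
Let $W\subseteq\mathbb A^m$ be smooth and equidimensional, defined by at most $m$ equations of degree at most $3$, and equipped with a map to $J$. For every affine linear subspace $\Lambda\subseteq\mathbb A^m$, we have $b_c(W\cap\Lambda,\cL_\chi)\leq A^m$.
\end{lemma}

\begin{proof}
The sheaf $\cL_\chi$ extends to a lisse sheaf on a normal compactification of $W$, since $J$ is projective. By a theorem of Deligne \cite{Illusie}, it has the same Euler characteristic as the constant sheaf. For a variety defined by $r$ equations of degree at most $3$ in $m$ variables, Adolphson and Sperber bound the absolute value of this Euler characteristic by $2^r4^m\binom{m+r}{r}$; see \cite[Theorem 5.27]{AS} and \cite{Katz}.

For a general hyperplane $H$, the variety $W\cap H$ is smooth. By the affine weak Lefschetz theorem, restriction to it is injective on cohomology with lisse coefficients in degrees less than $\dim W$. Using Poincar\'e duality, we get
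\[ b_c(W,\cL_\chi)\leq A^m+2\,b_c(W\cap H,\cL_\chi). \]
Induction on the dimension gives the lemma for $\Lambda=\mathbb A^m$.

In general, write $\Lambda=\{l_1=\dots=l_r=0\}$ with $r\leq m$. The sets $W\cap\{l_i\neq0\}$ cover $W-\Lambda$. Their intersections are smooth affine varieties of the same kind, after adding variables $z_i$ and equations $z_il_i=1$. The Mayer--Vietoris spectral sequence and excision complete the proof.
\end{proof}

\begin{lemma}\label{betti}
Let $h\colon Y\to B$ be the projection, and let $K$ be the pullback of $\Aut_\sigma$ to $B$. Then $b_c(Y,h^*K\otimes\cL_\chi)\ll A^d$.
\end{lemma}

\begin{proof}
By Mayer--Vietoris, we may replace $B$ by small affine open subsets, chosen independently of $C$. Let $\mathcal H$ be the endomorphism bundle of the universal bundle on $X\times B$. A globally generated bundle of rank $n^2$ on a curve is generated by $n^2+1$ sections. So we may assume that $\mathcal H$ is a subbundle of $\cO(ax_0)^{n^2+1}$ for some $a>2\gamma$. This inclusion splits over the affine scheme $(X-x_0)\times B$, by a projector $\Pi$ with a pole of bounded order along $x_0$.

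Now $Y$ is the closed subscheme of $B\times H^0(X,\cA^\vee(ax_0))^{n^2+1}$ defined by
\[ \Pi\iota=\iota,\qquad\iota(1)=1,\qquad\Pi\iota(y)\cdot\Pi\iota(y')=\iota(yy'). \]
These equations take values in $H^0(X,(\cA^\vee)^{\otimes i}(a'x_0))^{n^2+1}$, for $i\leq2$ and a bounded $a'$. The bundles $\cA^{\otimes i}$ have no subsheaves of positive degree, as they embed in trivial bundles on the Galois closure. By Riemann--Roch, there are at most $Ad+O(1)$ variables and equations.

The coefficients lie in a fixed finite-dimensional space of functions on $B$. Choose a closed embedding $B\subseteq\mathbb A^{m_0}$ in which these functions are linear and $B$ is cut out by quadrics. All the equations then have degree at most $3$.

By Lemma \ref{katz}, the restriction of $Rh_!\cL_\chi$ to any linear subspace of $\mathbb A^{m_0}$ has $b_c\ll A^d$. In the language of \cite{QST}, its complexity is $O(A^d)$. Complexity bounds $b_c$, and the complexity of a tensor product is at most a constant depending on $m_0$ times the product of the complexities \cite[Theorem 1.1]{QST}. Apply this to $K\otimes Rh_!\cL_\chi$.
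\end{proof}

\begin{proof}[Proof of Theorem \ref{period}]
Let $s_r$ be the sum of the trace function of $f^*\Aut_\sigma\otimes\cL_\chi$ over $J(\F_{q^r})$. By Theorem \ref{vanishing} and Deligne's theorem on weights, $s_r$ is a signed sum of $r$th powers of numbers of absolute value at most $q^{(g+\delta(C))/2+O(1)}$. The same is therefore true of $s'_r=\#\PGL_N(\F_{q^r})\,s_r$.

But $s_r'$ is the sum of the trace function of $h^*K\otimes\cL_\chi$ over $Y(\F_{q^r})$. By Lemma \ref{betti}, it is a signed sum of $O(A^d)$ many $r$th powers. Such an expression, valid for all $r$, is unique once opposite terms are cancelled. Hence $s_1\ll A^dq^{(g+\delta(C))/2}$. It remains to divide by $\#J(\F_q)\geq(\sqrt q-1)^{2g}\geq(q/12)^g$.
\end{proof}

\section{Application to almost all covers}

To an orthogonal Higgs field $\theta$ we attach the tuple $\tau(\theta)=(\tau_i)_{2\leq i\leq2n^2}$, where
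\[ \tau_i\in H^0(X,(\cA^\vee\otimes\omega)^{\otimes i}),\qquad\tau_i(y_1,\dots,y_i)=\tr(y_1\theta\,y_2\theta\cdots y_i\theta). \]
On diagonal idempotents, the values of the $\tau_i$ are the cyclic products $\theta_{j_1j_2}\theta_{j_2j_3}\cdots\theta_{j_ij_1}$. These generate the invariants of the diagonal torus acting by conjugation.

\begin{lemma}\label{traces}
Suppose that the geometric monodromy group of $C$ is primitive. If an algebraic set of dimension $s$ contains $\tau(\theta)$ for all orthogonal Higgs fields $\theta$, then $\delta(C)\leq s+\gamma$.
\end{lemma}

\begin{proof}
On a dense open subset of each component of $Z$, we can choose a family of nonzero orthogonal Higgs fields. So it suffices to show that, for $\theta\neq0$, the tuple $\tau(\theta)$ determines $L$ up to finitely many cosets of $\pi^*\Pic^0(X)$.

Draw an arrow $i\to j$ whenever $\theta_{ij}\neq0$. This graph is preserved by the monodromy group, so it contains a cycle. By primitivity it is strongly connected. The cyclic products therefore determine $\theta$ up to conjugation by a diagonal matrix, unique up to scalars. By Hilbert's Theorem 90, they determine $\theta\in\End_{k(X)}k(C)$ up to conjugation by $k(C)^\times$.

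Fix $\theta$. Then $L$ is a fractional ideal that is stable under $\theta$ at each point $x$, after trivializing $\omega$ there. By strong connectedness, $\cA_x$ and $\theta$ generate an order in the full matrix algebra. An order preserves only a bounded set of lattices up to scaling, and hence finitely many fractional ideals up to scaling. For almost all $x$ the order is maximal, and the lattice is unique up to scaling.
\end{proof}

For the rest of this section, $n\in\{3,4,5\}$ and $p>n$. We recall the parametrizations of covers of low degree, in the form given in \cite[\S\S3--4]{LVW} following Casnati and Ekedahl. Let $E$ and $F$ be the standard representations of the first and second factors below.
\[
\begin{array}{c|l|l}
n&G&V\\\hline
3&\GL_2&\Sym^3E\otimes\det E^{-1}\\
4&\{(g_1,g_2)\in\GL_3\times\GL_2:\det g_1=\det g_2\}&\Sym^2E\otimes F^\vee\\
5&\{(g_1,g_2)\in\GL_4\times\GL_5:\det g_1^2=\det g_2\}&E\otimes\det E^{-1}\otimes\bigwedge^2F
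\end{array}
\]
There is an open subset $V'\subset V$, with complement of codimension at least two, such that $[V'/G]$ is the stack of Gorenstein algebras of degree $n$. The underlying bundle of the algebra comes from the representation $R=1\oplus E^\vee$. The discriminant is an irreducible polynomial on $V$ transforming by $\det V$, and it is nonzero exactly on the open orbit, which has stabilizer $S_n$. There is a central cocharacter $z$ of $G$ acting on $V$ with weight one.

A cover of $X$ thus gives a $G$-torsor $Q$ and a section $\Phi$ of the associated bundle $V_Q$, with $\deg V_Q=2d$.

\begin{definition}
Let $I=\bigoplus_{i=2}^{2n^2}(R^\vee)^{\otimes i}$, with $\mathbb G_m$ acting on the $i$th summand with weight $i$. Let $S\subset V\times I$ be the closure of the set of pairs $(v,\tau(\theta))$, where $v$ has nonzero discriminant and $\theta\in\End(R)$ is orthogonal to the algebra of $v$.

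Given a projective curve, possibly reducible, with a $G$-torsor $Q$, a line bundle $M$ and a section $\Phi$ of $V_Q$, let $I_{Q,M}$ be the bundle associated to $I$. Define $S(\Phi,M)$ to be the set of sections $\tau$ of $I_{Q,M}$ such that $(\Phi,\tau)$ lies in $S$ at every point.
\end{definition}

The set $S(\Phi,M)$ is a closed cone for the weighted action of $\mathbb G_m$. An $S_n$-cover has geometric monodromy group $A_n$ or $S_n$, so Lemma \ref{traces} gives
\begin{equation}\label{deltaS}
\delta(C)\leq\dim S(\Phi,\omega)+\gamma.
\end{equation}

\begin{lemma}\label{tail}
On $\PP^1$, consider the torsor $z(\cO(a))$ with $a\geq2$. A general section $\Phi\in V\otimes H^0(\PP^1,\cO(a))$ satisfies $\dim S(\Phi,\cO)\leq A$.
\end{lemma}

\begin{proof}
A general $\Phi$ lands in $V'$ and meets the discriminant transversally. So it defines a smooth simply branched cover $C\to\PP^1$. This cover is connected because $\cA/\cO$ is a sum of negative line bundles, and hence it has monodromy group $S_n$. The torsor is rigid, so these covers form an open subset of the Hurwitz space, which is irreducible as $p>n$ \cite{Fulton}.

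Larson's theorem \cite[Theorem 1.2]{Larson} says that, for a general such cover, the locus of $L$ with $\pi_*L$ of a given splitting type is empty or smooth of codimension $h^1(\End\pi_*L)$. Equivalently, $H^1(\cA)\to H^1(\End\pi_*L)$ is always surjective. Thus $C$ has no nonzero orthogonal Higgs field.

Suppose that $\dim S(\Phi,\cO)>\sum_i2i\,n^i$. Then the cone contains a nonzero $\tau$ with each $\tau_i$ vanishing to order $2i$ at $\infty$. We regard $\tau_i$ as having coefficients in $\omega_{\PP^1}^i$, and show that $\tau$ comes from an orthogonal Higgs field.

At the generic point, $\tau$ is the tuple of invariants of a matrix with zero diagonal. Some cyclic product is nonzero, so by $S_n$-symmetry all the off-diagonal entries are nonzero. The matrices with invariants $\tau$ thus form a torsor under the torus $\operatorname{Res}_{k(C)/k(t)}\mathbb G_m/\mathbb G_m$. Such torsors are classified by a subgroup of the Brauer group of $k(t)$, which is trivial by Tsen's theorem. So $\tau=\tau(\theta)$ for some $\theta\in\End_{k(t)}k(C)$ orthogonal to $k(C)$.

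Fix $x\in\PP^1$ and trivialize $\omega_{\PP^1}$ near $x$. Let $w$ be a word of length at most $2n$ in $\theta$ and a basis of $\cA_x$. For $j\leq n$, the word $w^j$ contains $\theta$ at most $2n^2$ times, so its trace is regular at $x$. As $p>n$, the element $w$ is integral over $\cO_x$. Shirshov's height theorem says that a finitely generated algebra of $n\times n$ matrices is a finite module once all words of length at most $2n$ in the generators are integral. Hence $\cA_x$ and $\theta$ preserve a lattice. For almost all $x$ we may take this lattice to be $\cA_x$. These lattices define a line bundle with a nonzero orthogonal Higgs field, a contradiction.
\end{proof}

Fix a Borel subgroup of $G$, with $2\rho$ the sum of the positive roots. By reduction theory \cite{Harder}, every $G$-torsor on $X$ has a Borel reduction whose degree $\nu$ satisfies $\langle\alpha,\nu\rangle\geq-O(1)$ for all simple roots $\alpha$. We consider only such reductions. The bundle $V_Q$ is then filtered by line bundles of degrees $\langle w,\nu\rangle$, for $w$ the weights of $V$. The number $\langle2\rho,\nu\rangle$ measures the instability of $Q$.

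\begin{lemma}\label{codim}
For every $\varepsilon>0$ there are $a$ and $\kappa>0$, depending only on $\varepsilon$, with the following property. If $\deg V_Q=2d$ is large and $\langle2\rho,\nu\rangle\leq d/a$, then
\[ \{\Phi\in H^0(X,V_Q):\dim S(\Phi,\omega)\geq\varepsilon d\} \]
is closed of codimension at least $\kappa d$.
\end{lemma}

\begin{proof}
We choose $a$ at the end. The numbers $\langle w,\nu\rangle$ differ from $2d/\dim V$ by at most $Ad/a$. Let $m$ be the largest integer with $\langle w,\nu\rangle-am\geq m+2\gamma$ for all $w$. Choose distinct points $x_1,\dots,x_m\in X(k)$, and let $Q_0$ be the twist of $Q$ by $z(\cO(-a\sum x_j))$. Both $m$ and the degree $\nu-amz$ of $Q_0$ have size at most $Ad/a$. Hence
\begin{equation}\label{spine}
H^1\bigl(X,V_{Q_0}(-\textstyle\sum x_j)\bigr)=0,\qquad h^0(X,I_{Q_0,\omega})\leq Ad/a.
\end{equation}

Let $\mathcal X\to\mathbb A^1$ be the blowup of $X\times\mathbb A^1$ at the points $(x_j,0)$. Let $\mathcal D$ be the strict transform of $\sum x_j\times\mathbb A^1$. Equip $\mathcal X$ with the pullback of $\omega$, and with the pullback of $Q_0$ twisted by $z(\cO(a\mathcal D))$. Every fiber away from $0$ is $(X,Q,\omega)$. The fiber over $0$ is $(X,Q_0,\omega)$ with $m$ tails $(\PP^1,z(\cO(a)),\cO)$ attached.

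By \eqref{spine}, the bundle associated to $V$ has no $H^1$ on any fiber. Its sections thus form a vector bundle $\mathbf H$ over $\mathbb A^1$. Again by \eqref{spine}, restriction to the tails is a surjection
\begin{equation}\label{restrict}
\mathbf H_0\longrightarrow\bigoplus_{j=1}^m V\otimes H^0(\PP^1,\cO(a)).
\end{equation}

The sets $S(\Phi,\omega)$ are the fibers of a weighted affine cone over $\mathbf H$, so their dimension is upper semicontinuous. The locus $\mathbf B\subseteq\mathbf H$ where this dimension is at least $\varepsilon d$ is therefore closed. It is stable under scaling, because $z$ acts on all the data. Applying semicontinuity to this second cone gives $\dim\mathbf B_1\leq\dim\mathbf B_0$. It remains to bound $\mathbf B_0$.

Given $\Phi\in\mathbf H_0$, call a tail \emph{bad} if the restriction of $\Phi$ lies in the proper closed set excluded in Lemma \ref{tail}. Suppose there are $r$ bad tails. A section $\tau$ is determined by its restrictions to the components. The component $X$ contributes at most $Ad/a$ to the dimension, each good tail at most $A$, and each bad tail at most $h^0(I_{z(\cO(a)),\cO})\leq Aa$. Thus
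\[ \dim S(\Phi,\omega)\leq Ad/a+Aar. \]
Choose $a\geq\max(2,2A/\varepsilon)$. Then every $\Phi\in\mathbf B_0$ has at least $\varepsilon d/(2Aa)$ bad tails. By the surjectivity of \eqref{restrict}, the codimension of $\mathbf B_0$ is at least this number.
\end{proof}

To discard unstable torsors we use Bhargava's estimate for the cusp. Let $\nu$ be a dominant real cocharacter of $G$ with $\langle w,\nu\rangle<0$ for some weight $w$ of $V$. Suppose that the sum of the weight spaces with $\langle w,\nu\rangle\geq0$ contains a vector whose algebra is an $S_n$-field. Then
\begin{equation}\label{cusp}
\sum_w\max(\langle w,\nu\rangle,0)-\langle2\rho,\nu\rangle\leq\Bigl(1-\frac1{\dim V}\Bigr)\sum_w\langle w,\nu\rangle.
\end{equation}
For $n=3$ there is no such $\nu$. For $n=4$ and $n=5$, this is the inequality of exponents verified in the proofs of \cite[Lemma 11]{B4} and \cite[Lemma 11]{B5}. The reducibility criteria used there hold over any field, and are applied to function fields in \cite{BSW}.

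\begin{lemma}\label{unstable}
Only polynomially many degrees $\nu$, in terms of $d$, arise from $S_n$-covers of discriminant $q^{2d}$. For $a\geq20$, each $\nu$ with $\langle2\rho,\nu\rangle>d/a$ accounts for $O(q^{2d-d/a})$ of these covers.
\end{lemma}

\begin{proof}
Line bundles of negative degree have no sections. So there is a dominant $\nu'=\nu+O(1)$ such that the generic value of $\Phi$ lies in the sum of the weight spaces with $\langle w,\nu'\rangle\geq0$.

The restrictions of these weights to the derived group lie in no closed half-space. Otherwise $\Phi$ would have a limit under a one-parameter subgroup, with the same nonzero discriminant and infinite stabilizer. Hence $\nu=O(d)$, which is the first claim.

By Riemann--Roch, the number of Borel torsors of degree $\nu$ over $\F_q$, weighted by the inverse of the number of automorphisms, is $O(q^{-\langle2\rho,\nu\rangle})$. For each of them,
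\[ h^0(X,V_Q)\leq\sum_w\max(\langle w,\nu'\rangle,0)+O(1). \]
A cover has at most $n$ automorphisms. If no $\langle w,\nu'\rangle$ is negative, we get $O(q^{2d-\langle2\rho,\nu\rangle})$ covers. Otherwise \eqref{cusp} gives $O(q^{2d-d/20})$, since $\dim V\leq40$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Call an $S_n$-cover exceptional if $\dim S(\Phi,\omega)>\varepsilon d$. For the other covers, \eqref{deltaS} and Theorem \ref{period} give the stated bound when $q$ is large. We count the exceptional ones.

Let $j=\lfloor\varepsilon d/\dim I\rfloor$. For a torsor $Q$, let $W_Q$ be the set of $\Phi\in H^0(X_k,V_Q)$ such that $S(\Phi,\omega)$ contains a nonzero $\tau$ vanishing to order $j$ at $x_0$. This vanishing imposes at most $\varepsilon d$ homogeneous conditions, so every exceptional $\Phi$ lies in $W_Q$.

Conversely, given such a $\tau$ and a section $u$ of $\cO(\lfloor j/2n^2\rfloor x_0)$, the tuple $(u^i\tau_i)$ also lies in $S(\Phi,\omega)$. So for large $d$ we have $\dim S(\Phi,\omega)\geq\varepsilon'd$ on $W_Q$, where $\varepsilon'=\varepsilon/(4n^2\dim I)$. Take $a$ and $\kappa$ from Lemma \ref{codim} applied to $\varepsilon'$; its proof allows us to take $a\geq20$.

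Suppose that $\langle2\rho,\nu\rangle\leq d/a$. Then $\dim W_Q\leq2d-\kappa d+O(1)$. The pairs $(\Phi,\tau)$ above form an open subset of a variety defined by equations of degree at most $A$ in at most $Ad+O(1)$ variables. By B\'ezout's inequality, the degrees of the components of the closure of $W_Q$ sum to $O(A^d)$. Hence $W_Q$ has $O(A^dq^{2d-\kappa d})$ rational points.

Summing over torsors as in Lemma \ref{unstable}, and using that lemma for the remaining $\nu$, the number of exceptional covers is
\[ \ll d^A\bigl(A^dq^{2d-\kappa d}+q^{2d-d/a}\bigr). \]
For $q$ large in terms of $\varepsilon$, this is $O(D^{1-\eta})$ with $\eta=\frac14\min(\kappa,1/a)$.
\end{proof}

\section{Application to every cover}

In this section we work over $k$. Theorem \ref{every} follows from Theorem \ref{period} and the next two lemmas.

\begin{lemma}
If $n=3$ and $p\geq5$, then $\delta(C)\leq d/3+O(1)$.
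\end{lemma}

\begin{proof}
Let $\theta$ be an orthogonal Higgs field. Let $v$ be the element of $k(C)$ whose conjugates are $\theta_{23}\theta_{32}$, $\theta_{13}\theta_{31}$ and $\theta_{12}\theta_{21}$. The identity
\[ \tr(vy)=\tfrac12\tr(\theta^2)\tr(y)-\tr(\theta^2y) \]
shows that $v\in H^0(X,\cA^\vee\otimes\omega^2)$. Let $\Delta$ be the discriminant, let $\beta=\det\theta$, and let $w=\sqrt\Delta\,(\theta_{12}\theta_{23}\theta_{31}-\theta_{21}\theta_{32}\theta_{13})$. Then
\[ w^2=\Delta\beta^2-4\Delta\operatorname{Nm}(v). \]
The right side is regular, as $\cA^\vee$ is the inverse different. So $w$ is a section of $\det\cA^{-1}\otimes\omega^3$.

The solutions $(v,\beta,w)$ of this equation form a weighted cone, and they determine all the cyclic products of $\theta$. Imposing $\beta=0$ and $\tr v=0$ lowers the dimension of this cone by $O(1)$. By Lemma \ref{traces}, it suffices to bound the dimension of the set of sections $v$ of $E\otimes\omega^2$, where $E=(\cA/\cO_X)^\vee$, such that $\Delta\operatorname{Nm}(v)$ has even divisor. Up to sign, $\Delta\operatorname{Nm}$ is the binary cubic form of the cover. Its zero locus in the ruled surface of lines in $E$ is $C$.

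A nonzero $v$ spans a line subbundle $M\subset E\otimes\omega^2$, of some degree $t\geq0$. The corresponding section $\Sigma$ of the ruled surface satisfies
\[ \Sigma^2=d-2t+O(1),\qquad\Sigma\cdot C=2d-3t+O(1). \]
In particular, $t\leq2d/3+O(1)$. Write $\Sigma\cap C=\sum m_iP_i$ with distinct $P_i$, and let $o$ be the number of odd $m_i$. We may fix $t$ and the $m_i$. The divisor of $v$ as a section of $M$ has odd multiplicity exactly at these $o$ points. So $o\leq t$, and for a given $\Sigma$ the choices of $v$ have dimension at most $(t-o)/2+1$.

Next fix those $P_i$ with $p\mid m_i$, and consider the scheme of tuples $(\Sigma,(P_i))$. A tangent vector gives a normal vector field to $\Sigma$, which vanishes to order $m_i-1$ at $P_i$. This field determines the motion of $P_i$ when $p\nmid m_i$. Since
\[ \sum(m_i-1)\geq\tfrac12(\Sigma\cdot C-o)\geq d-2t-O(1), \]
the space of such fields has dimension $O(1)$.

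Finally, a multiple of $p$ is at least $5$, and is at least $10$ if it is even. So the number of points we fixed is at most $(\Sigma\cdot C)/10+o/2$. Up to $O(1)$, the total dimension is at most
\[ \frac{t-o}2+\frac{2d-3t}{10}+\frac o2=\frac{d+t}5\leq\frac d3.\qedhere \]
\end{proof}

The last argument studies how a Harder--Narasimhan filtration deforms, in the spirit of the Grauert--M\"ulich theorem.

\begin{lemma}
If $n\geq3$, $p$ is odd and $C$ has geometric monodromy group $S_n$, then $Z$ has codimension at least $d/(21n)-O(1)$.
\end{lemma}

\begin{proof}
Let $Z_0$ be a component of $Z$, of codimension $c$. Over a smooth dense open subset of $Z_0$, the Harder--Narasimhan filtrations of the bundles $N_L$ form a family. Fix $L$ in this subset and put $N=N_L$. Since $\deg N=d$ and $H^1(N)\neq0$,
\begin{equation}\label{spread}
\mu_{\max}(N)-\mu_{\min}(N)\geq\frac d{n(n-1)}-O(1).
\end{equation}

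For $\mu>0$, let $\mathcal E_\mu\subset\End N$ be the subbundle of endomorphisms raising the filtration by slope at least $\mu$. The adjoint action of $\cA$ on $N$ and the trace pairing give a map $\mathcal E_\mu\to\cA^\vee$. Let $r'$ be its generic rank.

A vector $\xi\in T_LZ_0\subseteq H^1(\cA)$ deforms $N$ by $\operatorname{ad}\xi$, and this deformation preserves the filtration. So $\operatorname{ad}\xi$ pairs to zero with $H^0(\mathcal E_\mu\otimes\omega)$. The image of this space in $H^0(\cA^\vee\otimes\omega)$ is thus conormal to $Z_0$, and has dimension at most $c$.

On the other hand, $\mathcal E_\mu\otimes\omega(-jx_0)$ is globally generated for $j\leq\mu-O(1)$. Indeed, a semistable bundle of slope $\lambda$ is a quotient of a sum of line bundles of degree at least $\lambda-2\gamma-1$. So the graded pieces of $\mathcal E_\mu$ are quotients of sums of line bundles of degree at least $\mu-O(1)$, which gives the required vanishing of $H^1$. Take $r'$ sections with generically independent images in $\cA^\vee$, and multiply them by $H^0(\cO(jx_0))$. We obtain $c\geq r'(\mu-O(1))$.

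Put $r=\lfloor(n+1)/3\rfloor$. For a suitable $\mu=c/r+O(1)$, this forces $r'<r$. Hence there is a $k(X)$-subspace $W\subseteq k(C)$, of dimension at least $n-\lfloor(n-2)/3\rfloor$, such that $\operatorname{ad}y$ lowers slopes by less than $\mu$ for each $y\in W$.

The generic fiber of $N$ is a line over the field $F_2$ of degree $n(n-1)$ attached to ordered pairs of sheets. The operator $\operatorname{ad}y$ is the element of $F_2$ with conjugates $y_i-y_j$. We claim that products of at most seven such elements, with $y\in W$, span $F_2$.

We check this after extending scalars to the Galois closure. By $S_n$-symmetry, an element of $W$ can then be prescribed on any $\dim W$ sheets. Divide the sheets other than $1$ and $2$ into three parts, each of size at least $\lfloor(n-2)/3\rfloor$. For $l=1,2,3$, choose $y^l,z^l\in W$ that agree outside the $l$th part with the indicator functions of sheets $1$ and $2$ respectively. Every pair $(i,j)$ avoids one of the parts. So
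\[ (1+y^1_i-y^1_j)\prod_{l=1}^3(y^l_i-y^l_j)(z^l_i-z^l_j) \]
equals $-2$ at $(i,j)=(1,2)$ and vanishes at all other pairs. The same works for each pair, proving the claim.

The top step of the filtration generates $N$ over $F_2$. Therefore $\mu_{\max}(N)-\mu_{\min}(N)\leq7\mu$. Comparing with \eqref{spread} and using $r\geq(n-1)/3$, we get $c\geq d/(21n)-O(1)$.
\end{proof}

\end{document}
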